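\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\H{\mathbf{H}}
\def\OL{\mathcal{O}}
\def\A{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\a{\mathfrak{a}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Frob{\mathrm{Frob}}
\def\Tr{\operatorname{Tr}}
\def\Ind{\operatorname{Ind}}
\def\ad{\operatorname{ad}}
\def\ord{\operatorname{ord}}
\def\len{\operatorname{length}}
\def\Qpbar{\overline{\Q}_p}
\def\Zpbar{\overline{\Z}_p}
\def\rbar{\overline{\rho}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Non-CM forms of partial weight one]{Non-CM Hilbert modular forms of partial weight one over real cyclotomic fields}
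\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $m>1$ prime to $6$ there is a Hilbert newform over $\Q(\zeta_m)^+$ of paritious partial weight one which does not have complex multiplication. Its weights are $1$ and $3$, and it comes from the cohomology of an explicit surface. Over $\Q(\sqrt5)$ the weight is $[3,1]$.
\end{abstract}

\maketitle

\section{Introduction}

A Hilbert modular form has \emph{partial weight one} if some, but not all, of its weights equal one. It is \emph{paritious} if all its weights have the same parity. No dimension formula counts forms of partial weight one, and for a long time the only known eigenforms had complex multiplication (CM). Moy and Specter \cite{MS} found by computer a conjugate pair without CM, of weight $[5,1]$ and level $14$ over $\Q(\sqrt5)$. Their search in weight $[3,1]$ produced nothing, and they remarked that no automorphic or motivic construction of such forms was in sight. Spaces of the non-paritious weight $[1,2]$ have since been computed by Mudigonda \cite{Mu}. In paritious weight we know of no examples in the literature beyond those of \cite{MS} and their twists, conjugates and base changes.

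This paper gives a motivic construction of infinitely many such forms, no two of which are related by those operations. The proof uses no machine computation.

\subsection{The Construction}
Let $n\ge5$ be divisible by neither $3$ nor $4$, and put $F_n=\Q(\cos\frac{2\pi}{n})$ and $K=\Q(\mu_{3n})$. For $0<j<n/2$ prime to $n$, let $\tau_j$ be the real place of $F_n$ with $\tau_j(\cos\frac{2\pi j}{n})=\cos\frac{2\pi}{n}$. Let $\q\nmid 6n$ be a prime of $K$ with residue field $\F_q$, and let $\eta,\omega,\psi$ be its $n$-th power, cubic and quadratic residue symbols, with $\psi(0)=0$. Set
\begin{equation}\label{eq:S}
S(\q)=\sum_{\substack{x,y,z\in\F_q\\ xyz=1}}\eta(x/y)\,\omega(z)\,\psi\big((1-x)(1-y)(1-z)\big).
\end{equation}
Up to normalization, this is a value at $1$ of one of Greene's functions ${}_3F_2$ \cite{G}. It is the trace of Frobenius on a rank two piece of the cohomology of a surface of the kind studied by Hirzebruch \cite{H}. The characters are chosen so that the Hodge type is $(1,1)$ at some embeddings and $(2,0)+(0,2)$ at all the others. Modulo $3$ the cubic character disappears and the representation becomes dihedral. Such congruences have been used for ${}_2F_1$ motives since Darmon \cite{Da}; see \cite{GPR,Tr} for recent work. A second congruence, modulo $8$, shows that the representation itself is not dihedral.

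The main difficulty is modularity, because each place above $3$ can carry both regular and irregular Hodge--Tate weights. In place of classicality theorems such as those of \cite{BT,P1,Ji}, we use the fact that the expected Fourier coefficients are algebraic integers. We start from Allen's theorem \cite{A2}, which extends work of B\"ockle \cite{Bo}, that each component of the deformation space contains an automorphic point. A counting argument then shows that the expected Fourier expansion is very well approximated $3$-adically by modular forms, and an auxiliary polynomial shows that it is modular. The idea of playing $p$-adic convergence against integrality goes back to Dwork; for modular forms see \cite{C,CDT}, and see \cite{BC} for a general framework.

\begin{theorem*}
Let $n\ge5$ be divisible by neither $3$ nor $4$, and suppose that the interval $(n/6,n/4)$ contains an integer prime to $n$. Then there is a cuspidal Hilbert newform $\pi_n$ over $F_n$, without CM, whose weight at $\tau_j$ is $1$ if $n/6<j<n/4$ and is $3$ otherwise. Both weights occur. At almost all primes $\pi_n$ satisfies the Ramanujan conjecture. At almost all primes which split completely in $K$, its unitary Hecke eigenvalue is $b(\q)S(\q)/q$, for a fixed character $b$ of finite order.

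In particular, for every $m>1$ prime to $6$, the field $\Q(\zeta_m)^+$ carries a non-CM newform of paritious partial weight one, and $\Q(\sqrt5)$ carries one of weight $[3,1]$.
\end{theorem*}

\begin{remark}
We also obtain such a form over every totally real extension of $F_n$ unramified at $3$ (Theorem~\ref{thm:exists}). By cyclic base change there is one over $\Q(\zeta_N)^+$ whenever $N$ has a prime factor at least $5$. We do not determine the levels. Nor do we decide whether examples exist over every totally real field $F\neq\Q$, or with arbitrarily large weights.
\end{remark}

\section{Hilbert Modular Forms}

Let $F$ be a totally real field of degree $d\ge2$, and let $\Sigma$ be its set of real embeddings. Fix an odd prime $p$ and an isomorphism $\C\cong\Qpbar$, and let $v$ be the valuation with $v(p)=1$. For $r\in\Z^\Sigma$ and $\nu\in F$ we write $\nu^r=\prod\tau(\nu)^{r_\tau}$ and $|r|=\sum r_\tau$. An integer also denotes the corresponding constant vector, and $\mathbf e_\tau$ is the unit vector at $\tau$. The letters $C,c$ denote positive constants which may change from line to line. Frobenius elements are geometric.

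\subsection{Newforms}
A \emph{modular form} is a holomorphic function on $\H^\Sigma$ which transforms with a given weight under some congruence subgroup of $\SL_2(F)$. It is holomorphic at the cusps by the Koecher principle, and it is cuspidal if its weight is not parallel. Put $q^\nu=\exp(2\pi i\sum\tau(\nu)z_\tau)$.

All our newforms $\pi$ are cuspidal of odd weight $2r+1$, with $r\in\Z_{\ge0}^\Sigma$. We regard them as unitary automorphic representations with central character of finite order, and write $L(s,\pi)=\sum\lambda_\pi(\a)N\a^{-s}$. We call $\pi$ \emph{regular} if all $r_\tau\ge1$. We use the following standard facts (see \cite{Sh} for the first two).
\begin{enumerate}
\item[(a)] For an integer $L\geq1$, the series $\sum_{\nu\equiv1\,(L)}\lambda_\pi(\nu)\nu^rq^\nu$, taken over totally positive $\nu\in\OL_F$, is modular of weight $2r+1$ on a group depending only on $L$ and the level of $\pi$. Conversely, let $\sum a(\nu)q^\nu$ be a cusp form of weight $2r+1$. Then there are finitely many newforms $\pi_i$ of this weight, constants $c_i$ and an integer $L'$ such that $a(\nu)=\nu^r\sum c_i\lambda_{\pi_i}(\nu)$ for all totally positive $\nu\equiv1\bmod L'$.
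\item[(b)] The number $N\a^{\max r_\tau}\lambda_\pi(\a)$ is an algebraic integer, and $|\lambda_\pi(\a)|\le N\a^2$. Galois conjugation permutes the systems $\lambda_\pi$, permuting the $r_\tau$ accordingly.
\item[(c)] There is a representation $\rho_\pi:G_F\to\GL_2(\Qpbar)$ with $\Tr\rho_\pi(\Frob_\p)=\lambda_\pi(\p)$ for almost all $\p$; in partial weight one this is due to Jarvis \cite{Ja}. It is induced if $\pi$ has CM. If $\pi$ is regular, it has Hodge--Tate weights $\pm r_\tau$ at $\tau$ \cite{Sk}.
\end{enumerate}

\subsection{Fourier Expansions}\label{sect:theta}
Let $\mathcal R$ be the ring of series $\sum a(\nu)q^\nu$, with $\nu\in\OL_F$ totally positive or zero, whose coefficients are bounded and lie in a finite extension of $\Q_p$. Order the exponents by trace, and then lexicographically. This is a well-ordering compatible with addition, so $v(\sum a(\nu)q^\nu)=\min v(a(\nu))$ is a valuation on $\mathcal R$. Let $\mathcal K$ be the completion of the fraction field. Congruences between series refer to this valuation.

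Fix totally positive $\alpha_1,\dots,\alpha_d\in\OL_F$ which are linearly independent over $\Q$, and a large integer $L$ divisible by $p$. With $\beta$ running over $\OL_F$, the theta series
\[
\theta_0=\sum_{\beta\equiv0\,(L)}q^{\beta^2},\qquad
\theta_1=\sum_{\beta\equiv1\,(L)}q^{\beta^2},\qquad
\theta_\tau=\sum_{\beta\equiv1\,(L)}\tau(\beta)q^{\beta^2}
\]
have valuation $0$ and weights $\frac12$, $\frac12$ and $\frac12+\mathbf e_\tau$. With $D_\tau=\frac1{2\pi i}\partial/\partial z_\tau$, put
\[
u_\tau=(\theta_\tau/\theta_1)^2,\qquad E_\tau=2D_\tau\theta_0/\theta_0,\qquad H=\Big(\theta_0\prod_\tau\theta_\tau\Big)^{4d}.
\]
Then $u_\tau$ has weight $2\mathbf e_\tau$, the form $H$ has parallel weight $h=2d(d+3)$, and
\[
u_\tau\equiv1,\qquad E_\tau\equiv0\pmod{p^{v(L)}}.
\]
The forms $x_0=\theta_0^4$ and $x_i=\theta_1(\alpha_iz)^4$ have weight $2$ and integer coefficients. For large $L$ their leading terms are $1$ and $q^{4\alpha_i}$. Hence distinct monomials of the same degree in $x_0,\dots,x_d$ have distinct leading exponents.

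Fix a congruence subgroup $\Gamma$ on which the $x_i$ and all products of two of the theta series are modular. Let $M_k$ be the space of forms in $\mathcal R$ of parallel weight $k$ on $\Gamma$, so that $\dim M_k=O(k^d)$. We need a Sturm bound.

\begin{lemma}\label{lem:sturm}
Every nonzero $G=\sum a(\nu)q^\nu\in M_k$, $k\ge1$, has a coefficient with $v(a(\nu))=v(G)$ and $\Tr\nu\le Ck$.
\end{lemma}

\begin{proof}
Scale so that $v(G)=0$. Consider the products of $G^{2j}$, $0\le j\le J$, with the monomials of degree $k(2J-j)$ in the $x_i$. They lie in $M_{4Jk}$ and number at least $(J+1)(Jk)^d/d!$. So they are linearly dependent for a suitable $J$ independent of $k$. Reducing a primitive relation gives $\sum\overline G{}^{2j}P_j(\overline x)=0$, with the $P_j$ homogeneous and not all zero. For the least $j$ with $P_j\ne0$, the series $P_j(\overline x)$ is a nonzero multiple of $\overline G$, and its leading exponent has trace $O(k)$. The same bound therefore holds for $\overline G$.
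\end{proof}

\begin{lemma}\label{lem:deriv}
Let $G=\sum a(\nu)\nu^rq^\nu$ be modular of weight $2r+1$ on $\Gamma$, and let $m\in\Z^\Sigma$ satisfy $m\ge r$. Then
\[
\sum_{0\le i\le m-r}\frac{(-E)^i}{i!}\prod_\tau\prod_{0\le l<i_\tau}\big((m_\tau-l)^2-r_\tau^2\big)\sum_\nu a(\nu)\nu^{m-i}q^\nu
\]
transforms under $\Gamma$ with weight $2m+1$.
\end{lemma}

\begin{proof}
Put $Y_\tau=1/(4\pi\operatorname{Im}z_\tau)$. With $Y_\tau$ in place of $E_\tau$, this is the Maass--Shimura derivative of $G$ of order $m-r$. Its transformation law is a polynomial identity in the $Y_\tau$, which are algebraically independent over the holomorphic functions. We may therefore replace the $Y_\tau$ by any functions which transform in the same way. The $E_\tau$ do so, because $E_\tau-Y_\tau=(D_\tau x_0-2Y_\tau x_0)/2x_0$ has weight $2\mathbf e_\tau$.
\end{proof}

\subsection{A Criterion for Modularity}
Put $t(k)=k/(\log k)^{2d}$.

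\begin{prop}\label{prop:alg}
Let $f=\sum a(\nu)q^\nu\in\mathcal R$ have coefficients in the ring of integers of a number field, with all conjugates of $a(\nu)$ bounded by a polynomial in $\Tr\nu$. Suppose that for every large $k$ there is a form $G_k\in\mathcal R$ of weight $2r+1+hk$ on $\Gamma$ with $v(fH^k-G_k)\ge t(k)$. Then $f$ is a modular form of weight $2r+1$.
\end{prop}

\begin{proof}
The series $f$ converges on $\H^\Sigma$. Put $g=f^2\prod_\tau\theta_\tau^{4(\max r-r_\tau)}$. It has the same integrality and growth properties as $f$. For a fixed $w\ge1$ there are elements $g_k\in H^{-2k}M_{2w+2hk}$ with $v(g-g_k)\ge t(k)$.

We first approximate the powers of $g$. Let $k_l=2^l$, fix a large $l_0$, and write
\[
g=g_{k_{l_0}}+\sum_{l>l_0}(g_{k_l}-g_{k_{l-1}}).
\]
The term of index $l$ has denominator $H^{2k_l}$ and valuation at least $t(k_{l-1})$. Let $t$ be large. In the expansion of $g^j$ modulo $p^t$ we need only the products for which these lower bounds sum to less than $t$. For each factor of index $l>l_0$ in such a product we have $k_l\le t^2$, and hence $k_l\le C(\log t)^{2d}\,t(k_{l-1})$. Thus for $j\le W$,
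\begin{equation}\label{eq:powers}
g^jH^{2k}\ \text{ is congruent modulo $p^t$ to an element of }M_{2wj+2hk},\quad k=\big\lceil C(W+t(\log t)^{2d})\big\rceil.
\end{equation}

Let $W$ be large, and consider
\[
\Theta=\sum_{j=0}^Wg^jP_j(x_0,\dots,x_d),
\]
where $P_j$ is homogeneous of degree $w(2W-j)$ with integer coefficients. There are at least $W^{d+1}/d!$ unknown coefficients. For $B\ge2$, each conjugate of $g$ or $x_i$, written $\sum b(\nu)q^\nu$, satisfies $\sum|b(\nu)|e^{-\Tr\nu/B}\le B^C$. So in a product of $O(W)$ of them, the coefficients of trace at most $B$ have size $B^{O(W)}$. There are $O(B^d)$ such exponents. By Siegel's lemma we can choose the $P_j$, not all zero and with coefficients of size $W^{O(W)}$, so that $\Theta$ has no terms of trace less than $cW^{1+1/d}$.

Suppose that $\Theta\ne0$. Let $\gamma$ be its leading coefficient, and let $B\ge cW^{1+1/d}$ be the trace of its leading exponent. All conjugates of $\gamma$ have size $B^{O(W)}$, so the product formula gives $v(\gamma)=O(W\log B)$. Now take $t=\lfloor c'B/(\log B)^{2d}\rfloor$ with $c'$ small. By \eqref{eq:powers}, $\Theta H^{2k}$ is congruent modulo $p^t$ to a form $G$ whose weight is so small that the bound of Lemma~\ref{lem:sturm} is less than $B$. All coefficients of $G$ of trace less than $B$ vanish modulo $p^t$. Hence $G\equiv0$, so $\Theta\equiv0\pmod{p^t}$ and $v(\gamma)\ge t$. This gives $B/(\log B)^{2d+1}=O(W)$, which is false for large $W$.

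Thus $\Theta=0$, and $g/x_0^w$ is algebraic over the field of $\Gamma$-invariant meromorphic functions. It has finitely many $\Gamma$-translates, so its stabilizer has finite index. Therefore $f^2$, and then $f$, transforms with the required weight under a subgroup of finite index. Since $F\ne\Q$ is totally real, this is a congruence subgroup \cite{Se1}.
\end{proof}

\section{A Modularity Theorem}

\begin{theorem}\label{thm:lift}
Let $\rho:G_F\to\GL_2(\Qpbar)$ be continuous, with determinant of finite order, and unramified outside a finite set $S$ containing the places above $p$. Let $r\in\Z_{\ge0}^\Sigma$ be non-constant. Assume the following.
\begin{enumerate}
\item $\rho$ is irreducible on every open subgroup, and is Hodge--Tate with weights $\pm r_\tau$ at $\tau$.
\item The traces of $\rho(\Frob_\p)$, $\p\notin S$, lie in a fixed number field. Every eigenvalue $\alpha$ has all its conjugates of absolute value $1$, and the fractional ideal $\alpha\prod_\tau\tau(\p)^{r_\tau}$ is integral.
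\item $\rbar$ lifts to the representation of a regular newform, unramified outside $S$, which has determinant $\det\rho$ and is potentially diagonalizable above $p$. The group $\rbar(G_{F(\zeta_p)})$ is adequate, and $H^0(G_{F_\p},\ad^0\rbar(1))=0$ for all $\p\mid p$.
\end{enumerate}
Then $\rho\cong\rho_\pi$ for a newform $\pi$ of weight $2r+1$.
\end{theorem}

We may assume that $d$ is even. Otherwise choose a totally real quadratic extension of $F$, split above $p$ and linearly disjoint from the field cut out by $\rbar$ and $\zeta_p$. The hypotheses hold over it. The resulting newform is Galois invariant by strong multiplicity one, so it descends to a newform over $F$ of weight $2r+1$ \cite{La}. By (1), $\rho$ is a twist of the representation attached to the descent.

\subsection{Classical Points}
Let $\OL$ be the ring of integers of a large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. Let $R$ be the universal ring for deformations of $\rbar$ which are unramified outside $S$ and have determinant $\det\rho$. Let $z_0:R\to\OL$ correspond to $\rho$. For $\a$ prime to $S$, define $T_\a\in R$ by
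\[
\sum T_\a N\a^{-s}=\prod_{\p\notin S}\det\big(1-\rho^{\rm univ}(\Frob_\p)N\p^{-s}\big)^{-1}.
\]
We use two results of Allen, valid under (3). Every irreducible component of $\operatorname{Spec}R$ contains the point of a regular newform \cite[\S6.1]{A2}. At such a point $H^2(G_{F,S},\ad^0)=0$ \cite[Theorem B]{A1}, so $R[1/p]$ is regular of dimension $2d$ there. Let $R_0$ be the domain of an irreducible component containing $z_0$, and let $\pi_0$ be such a newform on it. Then $\dim R_0=2d+1$, and no other component contains $\pi_0$.

Let $B$ be the quaternion algebra over $F$ ramified exactly at infinity. Choose a level $U=U^pU_p\subset\GL_2(\mathbf A_F^\infty)$, maximal outside $S$, with $U_p$ the principal congruence subgroup of level $p^{a_0}$. We take it so small that $\pi_0^U\ne0$ and every conjugate of $B^\times$ meets $U\cdot(\mathbf A_F^\infty)^\times$ in $F^\times$. Let $\A_k$ be the set of regular newforms with $U$-fixed vectors, the same central character as $\pi_0$, and weights at most $2k+1$. Then $\#\A_k=O(k^{2d})$.

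\begin{lemma}\label{lem:many}
There are a quotient domain $T$ of $R_0$ and constants $c,\delta>0$ with the following properties. For large $k$, at least $ck^{2d}$ members of $\A_k$ are points of $T$. Each of them maps $\m_T$ to elements of valuation at least $\delta$.
\end{lemma}

\begin{proof}
Let $\cS$ be the module of continuous $\OL$-valued functions on $B^\times\backslash\GL_2(\mathbf A_F^\infty)/U^p$ with the central character corresponding to $\det\rho$ (compare \cite[\S1]{Ta}). The group $U'=U_p\cap\SL_2$ is uniform of dimension $3d$, and as a $U'$-module $\cS$ is a finite sum of copies of $C(U',\OL)$. Let $\cS_k\subset\cS$ consist of the functions whose components are polynomials, odd and of degree less than $2k$ in the matrix entries at each $\tau$. By Jacquet--Langlands,
\[
\cS_k\otimes\Qpbar=\bigoplus_{\pi\in\A_k}\pi^U\otimes V_\pi,
\]
where $V_\pi$ is the algebraic representation given by the weight of $\pi$. Each summand has dimension $O(k^d)$.

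Let $U'_j\subset U'$ be the subgroup of level $p^{a_0+j}$. For a matrix in $U'$ with first column $(a,c)$ and first row $(a,b)$, the coordinates $p^{-a_0}(a^2-1,ab,ac)$ identify $U'/U'_j$ with $(\Z/p^j)^{3d}$. Binomial coefficients of degree less than $p^j$ in these $3d$ coordinates span the $\F$-valued functions on this set. Multiplying them by $\prod\tau(a)\equiv1$ makes them odd at each $\tau$. Hence the image of $\cS_k$ in $\cS/\varpi$ contains all $U'_j$-invariant vectors once $k\ge Cp^j$. In particular $\bigcup\cS_k$ is dense.

The ring $R$ acts on the direct summand of $\cS$ belonging to $\rbar$, with $T_\a$ acting on $\pi$ by $\lambda_\pi(\a)$. Let $\mathbf T$ be its image, let $\mathfrak P\subset\mathbf T$ be a minimal prime contained in the kernel of $\pi_0$, and put $T=\mathbf T/\mathfrak P$. This is a quotient of $R_0$, because $\pi_0$ lies on only one component of $R$. Choose a nonzero $y\in\mathbf T$ with $y\mathfrak P=0$, and extend it by zero to $\cS$.

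The operator $y$ is given by a matrix over $\OL[[U']]$. After dividing by a power of $\varpi$, some entry is nonzero in $\F[[U']]$. The graded ring of $\F[[U']]$ is $\F[X_1,\dots,X_{3d}]$, and that of $\F[U'/U'_j]$ is its quotient by the $X_i^{p^j}$. Looking at the leading form, we see that this entry has rank at least $(p^j-C)^{3d}$ on $\F[U'/U'_j]$. So $y$ has rank at least $ck^{3d}$ on $\cS_k$. Thus $y$ is nonzero on at least $ck^{2d}$ members of $\A_k$, and these are points of $T$.

Finally, $U_p$ acts trivially modulo $\varpi$ on the standard lattice in each $V_\pi$. So the $\OL$-valued forms of level $U$ and any fixed weight reduce to a sum of copies of one finite Hecke module, independent of the weight. A fixed power of $\m_R$ kills its $\rbar$-part, and this gives $\delta$. (This last observation is in the spirit of \cite{P2}.)
\end{proof}

The next lemma says that these points are not $p$-adically too close together.

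\begin{lemma}\label{lem:det}
For every subset $Z\subset\A_k$, $k\ge2$, there are $\#Z$ ideals $\a_i$ prime to $S$ with
\[
v\big(\det(\lambda_\pi(\a_i))_{\pi\in Z,\,i}\big)\le Ck^{2d+1}\log k.
\]
\end{lemma}

\begin{proof}
The entries are $p$-integral, so by Laplace expansion it suffices to treat $Z=\A_k$. We first argue as in \cite{DK}. Fix a smooth $\phi\ge0$ with compact support in $(0,\infty)$ and $\phi(1)=1$. Consider the Gram matrix
\[
\mathcal G_{\pi,\pi'}=\sum_{\a,\mathfrak b\text{ prime to }S}\lambda_\pi(\a)\overline{\lambda_{\pi'}(\a)}\,\phi\big(N(\a\mathfrak b^2)/X\big).
\]
If $X$ is the norm of the square of an ideal prime to $S$, the diagonal entries are at least $1$. The Dirichlet series underlying $\mathcal G_{\pi,\pi'}$ is $L^S(s,\pi\times\widetilde\pi')$. For $\pi\ne\pi'$ it is entire, and by the functional equation it is $O((k+|s|)^C)$ on $\operatorname{Re}s=-2$. Shifting the contour to that line gives $\mathcal G_{\pi,\pi'}=O(k^CX^{-2})$. So $\mathcal G$ is diagonally dominant for some $X\le k^{C}$. Hence there are ideals $\a_i$ of norm at most $k^C$ for which the determinant $D$ is nonzero.

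By (b), $D\prod N\a_i^k$ is an algebraic integer whose conjugates have size $\exp(O(k^{2d+1}\log k))$. The set $\A_k$ is stable under the absolute Galois group of a fixed number field, so the square of this integer lies in that field. The product formula gives the bound.
\end{proof}

\subsection{Interpolation}

\begin{lemma}\label{lem:interp}
Let $A$ be a complete Noetherian local $\OL$-flat domain with finite residue field, equipped with a local homomorphism $R\to A$. Let $\delta>0$. For each large $k$, let $Z_k$ be a set of $\OL$-algebra homomorphisms $z:A\to\Zpbar$ with $v(z(\m_A))\ge\delta$, whose restrictions to $R$ include $ck^{2d}$ members of $\A_k$. Then $\dim A\ge2d+1$. If equality holds and $k$ is large, every $x\in A$ killed by all of $Z_k$ has $\m_A$-adic order
\[
\ord x\ge c'k/(\log k)^{2d-1}.
\]
\end{lemma}

\begin{proof}
Write $\m=\m_A$, and choose $s\ge ck^{2d}$ elements of $Z_k$ lying over distinct newforms. They define a map $A/(x,\m^N)\to(\Zpbar/p^{\delta N})^s$. Normalize lengths by $v$. By Lemma~\ref{lem:det}, the span of the images of the $T_{\a_i}$ has length at least $s\delta N-Ck^{2d+1}\log k$. Taking $N=\lceil C_1k\log k\rceil$ with $C_1$ large, we get
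\begin{equation}\label{eq:length}
\len A/(x,\m^N)\ge ck^{2d}N.
\end{equation}
For $x=0$ the left side is $O(N^{\dim A})$, so $\dim A\ge2d+1$.

Now suppose that equality holds and $x\ne0$. We use Rees's form of Izumi's theorem \cite{R,HS}. In a complete local domain the Rees valuations of $\m$, normalized to be $1$ on $\m$, are bounded by constant multiples of one another. Their minimum differs from $\ord$ by a bounded amount. It follows that $\ord(xy)\le\ord y+e$ for all $y$, with $e=C(\ord x+1)$. Thus $(\m^N:x)\subset\m^{N-e}$, and
\[
\len A/(x,\m^N)=\len(\m^N:x)/\m^N\le CeN^{2d}.
\]
Comparing this with \eqref{eq:length} proves the lemma.
\end{proof}

Applied to $T$, the lemma shows that $T=R_0$. In particular $z_0$ is a point of $T$.

Next we enlarge $T$ so that it contains the Hodge--Tate weights. Let $\widetilde T$ be its normalization. The rigid generic fibre $\mathfrak X$ of $\widetilde T$ is normal and connected \cite[7.3.5]{dJ}. Let $t_i$ be generators of $\m_T$. For small rational $\delta>0$, the affinoid $X_0=\{v(t_i)\ge\delta\}$ contains all points above $z_0$ and above the members of the $\A_k$. The space $\mathfrak X$ is the increasing union of the open sets $\mathfrak U_N=\{|t_i^N|<|\varpi|\}$. As $X_0$ has finitely many connected components, it lies in a single connected component $\mathfrak U$ of some $\mathfrak U_N$.

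Let $A$ be the ring of functions on $\mathfrak U$ bounded by $1$. The space $\mathfrak U_N$ is the generic fibre of $\widetilde T[[y_i]]/(t_i^N-\varpi y_i)$. By \cite[7.4.1]{dJ}, $A$ is a factor of the normalization of the $\OL$-flat quotient of this ring. So $A$ is a complete local domain of dimension $2d+1$. Extend $z_0$ to $A$, and let $Z_k$ be the finite set of all points of $A$ above members of $\A_k$. All these points lie in $X_0$. By the maximum principle on $X_0$, they satisfy $v(z(\m_A))\ge\delta'$ for a fixed $\delta'>0$.

By Sen's theory in families \cite{Sen}, the Sen polynomial of $\rho^{\rm univ}$ at $\tau$ is $X^2-\Omega_\tau$ for an analytic function $\Omega_\tau$ on $\mathfrak X$. Since $\mathfrak U$ lies in an affinoid, $p^e\Omega_\tau\in A$ for some integer $e\ge0$ and all $\tau$. We have $z_0(\Omega_\tau)=r_\tau^2$. Likewise $z(\Omega_\tau)=r_\tau'^2$ if $z\in Z_k$ has weight $2r'+1$.

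Let $J_k\subset A$ be the common kernel of $Z_k$, and put $t=\lceil t(k)\rceil$. Lemma~\ref{lem:interp} gives $z_0(J_k)\subset p^t\Zpbar$ for large $k$. The $\OL$-module $A/J_k$ is finite and free, so $z_0\bmod p^t$ lifts to an $\OL$-linear map $\mu_k:A/J_k\to\Zpbar$. The set $Z_k$ is stable under the absolute Galois group of $\OL[1/p]$, so it spans the $\Qpbar$-valued linear forms on $A/J_k$. Thus
\begin{equation}\label{eq:mu}
\mu_k=\sum_{z\in Z_k}c_zz\quad(c_z\in\Qpbar),\qquad\mu_k\equiv z_0\pmod{p^t}\ \text{ on }A.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:lift}}
In \S\ref{sect:theta}, take $L$ divisible by $p^{e+4}$ and by the primes of $S$. Take $\Gamma$ so small that the series in (a) are modular on $\Gamma$ for all members of all $\A_k$. Put
\[
f=\sum_{\nu\equiv1\,(L)}z_0(T_\nu)\nu^rq^\nu.
\]
By (2), its coefficients satisfy the hypotheses of Proposition~\ref{prop:alg}. To approximate $f$ we interpolate Lemma~\ref{lem:deriv} $p$-adically, much as the Gauss--Manin connection is interpolated in \cite{AI}. For an $\OL$-linear map $\mu:A\to\Zpbar$ with values in a finite extension, and for $m\in\Z^\Sigma$, set
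\[
\Phi_\mu(m)=u^{r-m}\sum_{i\ge0}\frac{(-E)^i}{i!}\sum_{\nu\equiv1\,(L)}\mu\Big(T_\nu\prod_\tau\prod_{0\le l<i_\tau}\big((m_\tau-l)^2-\Omega_\tau\big)\Big)\nu^{m-i}q^\nu .
\]

Let $\Delta_\tau$ be the forward difference in $m_\tau$. Let $\mathcal C$ be the set of functions $\varphi:\Z^\Sigma\to\mathcal K$ with $v(\Delta^j\varphi)\ge|j|$ everywhere, for all $j\ge0$. It is a ring, closed under limits. It contains the integral constants, the functions $pm_\tau$ and $u^{-m}$, and $\sum_{\nu\equiv1\,(L)}a(\nu)\nu^mq^\nu$ for integral $a(\nu)$. Each $p^{e+2}((m_\tau-l)^2-\Omega_\tau)$ is a polynomial in $pm_\tau$ over $A$, and $v(E^i/i!)\ge(e+3)|i|$. So the term of index $i$ in $\Phi_\mu$ lies in $p^{|i|}\mathcal C$. Hence the sum converges and $\Phi_\mu\in\mathcal C$.

In $\Phi_{z_0}(r)$ every term with $i\ne0$ has a factor $r_\tau^2-z_0(\Omega_\tau)=0$, so $\Phi_{z_0}(r)=f$. By \eqref{eq:mu} and Newton's interpolation formula,
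\[
f\equiv\Phi_{\mu_k}(r)\equiv\sum_{|j|<t}\binom{r-k}{j}(\Delta^j\Phi_{\mu_k})(k)\pmod{p^t}.
\]
The right side is a finite linear combination of the $\Phi_z(m)$ with $z\in Z_k$ and $k\le m_\tau\le2k$. If $z$ has weight $2r'+1$, then $r'\le m$, and the terms of $\Phi_z(m)$ vanish unless $i\le m-r'$. By Lemma~\ref{lem:deriv}, $\Phi_z(m)$ transforms under $\Gamma$ with weight $2r+1$. Its denominator divides $H^k$. Proposition~\ref{prop:alg} now shows that $f$ is a modular form. It is cuspidal, since $r$ is non-constant.

By (a), there are newforms $\pi_i$ of weight $2r+1$ with $z_0(T_\nu)=\sum c_i\lambda_{\pi_i}(\nu)$ for all totally positive $\nu\equiv1\bmod L'$, where $L\mid L'$. We claim that, for some $i$, we have $z_0(T_\p)=\lambda_{\pi_i}(\p)$ for almost all primes $\p$ in the trivial narrow ray class modulo $L'$. If not, choose distinct such primes $\p_i$ with $z_0(T_{\p_i})\ne\lambda_{\pi_i}(\p_i)$. Expand $\prod_i(T_{\p_i}-\lambda_{\pi_i}(\p_i))$ as a combination of the $T_\nu$. The identity above shows that $z_0$ kills this product, a contradiction.

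By Chebotarev, $\rho$ and $\rho_{\pi_i}$ have the same trace over the ray class field. By (1), $\rho$ is a twist of $\rho_{\pi_i}$ by a character of finite order. \qed

\section{The non-CM Forms}

We now take $p=3$, and let $n$, $F=F_n$ and $K$ be as in the Main Theorem.

\subsection{The Surface}
Let $T^\circ$ be the part of the torus $xyz=1$ on which $\Delta=(1-x)(1-y)(1-z)$ is invertible. Let $Y\to T^\circ$ be the cover
\[
X^n=x/y,\qquad Z^3=z,\qquad w^2=\Delta,
\]
with group $\mu_n\times\mu_3\times\mu_2$. Let $M\subset H^2_c(Y_{\overline\Q},\overline\Q_3)$ be the subspace on which this group acts by its tautological character. Define $M_0$ in the same way, but with the trivial character of $\mu_3$.

At an embedding of $K$ above $\tau_j$, the corresponding local system on $T^\circ(\C)$ is that of $x^{t_1}y^{t_2}z^{t_3}\Delta^{-1/2}$. Here the \emph{exponents} $(t_1,t_2,t_3)$ are $(\theta,-\theta,\pm\frac13)$ for $M$ and $(\theta,-\theta,0)$ for $M_0$, with $\theta=\pm j/n$. No difference $t_a-t_b$ is $\frac12$ modulo $\Z$.

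\begin{lemma}\label{lem:hodge}
The spaces $M$ and $M_0$ have dimension two and are pure of weight two. The corresponding parts of $H^i_c$ vanish for $i\ne2$. The Hodge type is $(2,0)+(0,2)$ if the exponents lie in an open half of the circle $\mathbf R/\Z$, and is $(1,1)$ otherwise. Thus above $\tau_j$, the space $M$ has type $(1,1)$ exactly when $n/6<j<n/4$, and $M_0$ has type $(1,1)$ exactly when $j>n/4$. Over $\Q(\mu_n)$, the representation $M_0$ is crystalline above $3$.
\end{lemma}

\begin{proof}
Compactify the torus to the toric del Pezzo surface of degree $6$, and blow up $(1,1,1)$. The complement of $T^\circ$ is a normal crossings divisor with ten components. The local monodromy is $-1$ along the curves $x=1$, $y=1$, $z=1$ and along the exceptional curve. Along the six toric divisors, where $\Delta$ has simple poles, it is $-e^{2\pi i(t_a-t_b)}$. It is never trivial, so cohomology with and without supports agree. As $T^\circ$ is affine, the cohomology is concentrated in degree two and is pure. Its dimension is the Euler characteristic of $T^\circ$, which is $2$.

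The $(2,0)$-part consists of the square integrable holomorphic forms of the given character. These are combinations of the forms
\[
x^{s_1}y^{s_2}z^{s_3}\Delta^{-1/2}\,\frac{dx\,dy}{xy},\qquad s_a\equiv t_a\bmod\Z,\qquad|s_a-s_b|<\tfrac12.
\]
The inequalities come from the six toric divisors, and $|\Delta|^{-1}$ is locally integrable on the torus. There is one such form if the exponents lie in an open half circle, and none otherwise. The condition is unchanged by negating the exponents, so the $(0,2)$-part has the same dimension. The ranges of $j$ follow by inspection.

The normalization of our compactification in $Y/\mu_3$ has only tame toric singularities over $\Z[1/2n]$. Resolving them gives a smooth projective model, and $M_0$ is a subquotient of its $H^2$. This proves the last claim.
\end{proof}

The same resolution, applied to $Y$, shows that $M$ has good reduction outside $6n$. By the Lefschetz formula, the trace of $\Frob_\q$ on $M$ is $S(\q)$. (The opposite convention for the characters changes this only by the factor $\psi(-1)$.) Put $r_{\tau_j}=0$ if $n/6<j<n/4$, and $r_{\tau_j}=1$ otherwise.

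\subsection{Descent}
The surface $Y$ has commuting automorphisms, defined over $\Q(i)$,
\[
s=(y,x,z,X^{-1},Z,w),\qquad\iota=(x^{-1},y^{-1},z^{-1},X^{-1},Z^{-1},iw).
\]
Here $s^2=1$, and $\iota^2$ acts on $M$ and $M_0$ as $-1$. An element $g\in G_F$ acts on each of $\mu_n$ and $\mu_3$ by a sign. Exactly one $w_g\in\{1,s,\iota,s\iota\}$ acts on them by conjugation with the same signs. The operators $w_gg$ preserve $M$ and $M_0$. They are multiplicative up to a locally constant cocycle with values $\pm1$, the same for both spaces. By Tate's theorem $H^2(G_F,\Q/\Z)=0$ \cite[\S6]{Se2}, there is a locally constant function $b$, with values in roots of unity, such that $g\mapsto b(g)w_gg$ is a homomorphism. Let $\rho$ and $\rho_0$ be the resulting representations of $G_F$ on $M(1)$ and $M_0(1)$.

The representation $\rho$ is finitely ramified and has Hodge--Tate weights $\pm r_\tau$. In particular $\det\rho$ has finite order. The same argument applies to $\det\rho_0$.

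\begin{lemma}\label{lem:int}
The representation $\rho$ satisfies hypothesis \textup{(2)} of Theorem~\ref{thm:lift}. The semisimplified reductions of $\rho$ and $\rho_0$ are isomorphic.
\end{lemma}

\begin{proof}
For $g$ a Frobenius element, the Lefschetz formula expresses the trace of $w_gg$ on $M$ as a sum, over the fixed points of a twisted Frobenius on $T^\circ$, of values of our character. So the traces of $\rho$ lie in a fixed cyclotomic field. The sum for $M_0$ differs termwise by cube roots of unity, which reduce to $1$. This proves the second assertion.

The remaining conditions can be checked on a power of Frobenius, and hence at a prime $\q$ of $K$, of norm $q=\ell^f$. The eigenvalues $\alpha,\alpha'$ of $\Frob_\q$ on $M$ are algebraic integers, and all their conjugates have absolute value $q$ by Deligne's theorem. Fix a valuation $v_\ell$ of $\overline\Q$ with $v_\ell(\ell)=1$. It induces $\q$ through $f$ embeddings $\tau$ of $K$. Suppose that $f_0$ of these have $r_\tau=0$. We must show that $v_\ell(\alpha),v_\ell(\alpha')\ge f_0$. Since $v_\ell(\alpha\alpha')=2f\ge2f_0$, it suffices to show that $v_\ell(S(\q))\ge f_0$.

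Put $(\chi_1,\chi_2,\chi_3)=(\eta,\eta^{-1},\omega)$ and $J(\xi)=\sum_{x\ne0}\xi(x)\psi(1-x)$. Then
\[
S(\q)=\frac1{q-1}\sum_\xi J(\chi_1\xi)J(\chi_2\xi)J(\chi_3\xi).
\]
At each of the $f$ embeddings, a character of $\F_q^\times$ is the $(q-1)t$-th power of the corresponding Teichm\"uller character, for some $t\in\Q/\Z$. For $\chi_1,\chi_2,\chi_3$ these numbers are the exponents of $M$ at that embedding. By Stickelberger's theorem, $v_\ell(J(\xi))$ is the number of embeddings at which the number $t$ of $\xi$ lies in $(0,\frac12)$. If $r_\tau=0$, every open half circle contains one of the three exponents. So each of the $f_0$ embeddings contributes at least $1$ to the valuation of every term.
\end{proof}

\subsection{Reduction Modulo $3$}

\begin{lemma}\label{lem:mod3}
We have $\rho_0=\Ind_{F(i)}^F\xi$ for an algebraic Hecke character $\xi$. If $\varphi$ is the ratio of $\xi$ to its conjugate, then $\overline\varphi{}^2$ is nontrivial on inertia at every place above $3$.
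\end{lemma}

\begin{proof}
The automorphism $\sigma=s\iota$ preserves $M_0$, and $\sigma^2=-1$ there. The operator $\rho_0(g)$ commutes with $\sigma$ if $g$ fixes $i$, and anticommutes with it otherwise. So the eigenspaces of $\sigma$ are lines, and $\rho_0$ is induced from a character $\xi$ of $G_{F(i)}$. This character is Hodge--Tate, hence algebraic.

If $g$ lies in an inertia group above $3$, then $w_g\in\{1,\sigma\}$. So on inertia, $\varphi$ agrees up to sign with the ratio $\varphi_0$ of the two characters of $G_{\Q(\mu_n,i)}$ on $M_0$. Let $f$ be the residue degree of $3$ in $\Q(\mu_n,i)$. The character $\varphi_0$ is crystalline, with Hodge--Tate weights $2d_0,\dots,2d_{f-1}$, where $d_l\in\{0,\pm1\}$. Its reduction on inertia is therefore the $2D$-th power of a fundamental character of level $f$, where $D=\sum d_l3^l$.

As $l$ varies, the parameter $\theta$ runs through an orbit of multiplication by $3$ on $\mathbf R/\Z$. We have $d_l\ne0$ exactly when $\|\theta\|<\frac14$, where $\|\cdot\|$ is the distance to $\Z$. If $\|\theta\|$ and $\|3\theta\|$ are both less than $\frac14$, then $\|3\theta\|=3\|\theta\|$. So no nonzero orbit stays in this region. Applying this to $\theta+\frac12$ shows that our orbit does not stay outside it either. Hence both zero and nonzero digits $d_l$ occur.

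If $\overline\varphi{}^2$ were trivial on inertia, then $3^f-1$ would divide $4D$. So $D$ would be $0$, $\pm(3^f-1)/2$ or $\pm(3^f-1)/4$. The unique expansions of these numbers with $f$ digits in $\{0,\pm1\}$ have digits which are all zero, all $\pm1$, and alternately $1$ and $-1$, respectively. This is a contradiction.
\end{proof}

\subsection{Reduction Modulo $8$}

\begin{lemma}\label{lem:mod8}
The representation $\rho$ is not induced from $F(i)$.
\end{lemma}

\begin{proof}
Suppose that it is. Then $S(\q)=0$ for almost all degree one primes $\q$ of $K$ with $q\equiv3\bmod4$. Fix such a prime. On $\F_q^\times$ write $\psi(1-x)=1-\delta(x)-2e(x)$, where $\delta$ is the indicator function of $1$ and $e$ is that of the $x$ with $1-x$ a nonsquare. Put $U_{ab}=\sum_x(\chi_a/\chi_b)(x)e(x)$.

Since $-1$ is a nonsquare, $e(x)+e(1/x)-2e(x)e(1/x)$ is the indicator function of the squares other than $1$. Since $(\chi_a/\chi_b)^2\ne1$ for $a\neq b$, it follows that
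\begin{equation}\label{eq:U}
2\sum_x(\chi_a/\chi_b)(x)e(x)e(1/x)=U_{ab}+U_{ba}+1.
\end{equation}
Expand \eqref{eq:S} in powers of $\delta+2e$. The terms of degree $0$ and $1$ vanish. The terms of degree $2$ give $\sum_c(1+2U_{ac})(1+2U_{bc})$, where $\{a,b,c\}=\{1,2,3\}$. By \eqref{eq:U}, the term of degree $3$ is congruent to $-1-2\sum_{a<b}(U_{ab}+U_{ba}+1)$ modulo $8$. Hence $S(\q)\equiv4(1+\sum_cU_{ac}U_{bc})\bmod8$. Also $U_{ba}\equiv U_{ab}+1\bmod2$ by \eqref{eq:U}. Therefore
\begin{equation}\label{eq:Q}
S(\q)/4\equiv Q(U_{12},U_{23},U_{31})\pmod2,
\end{equation}
where $Q(A,B,C)=AB+BC+CA+A+B+C+1$.

We now work in $\overline\F_2$. Let $N$ be the odd part of $3n$, and let $\zeta=e^{2\pi i/N}$. The three characters $\chi_1/\chi_2=\eta^2$, $\chi_2/\chi_3=\eta^{-1}\omega^{-1}$ and $\chi_3/\chi_1=\eta^{-1}\omega$ reduce to fixed powers $a_1,a_2,a_3\in\Z/N$ of the $N$-th power residue symbol. These are nonzero, and no two are equal up to sign.

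The product of $1-x$ over the $x\ne1$ with $x^{(q-1)/N}=\zeta^b$ is $1-\zeta^b$ if $b\ne0$, and is $-1/N$ if $b=0$. Let $\epsilon_b:G_K\to\F_2$ be the Kummer character of this number. Define a homomorphism
\[
u:G_K\to\overline\F_2^{\,3},\qquad u(g)=\Big(\sum_{b\in\Z/N}\epsilon_b(g)\zeta^{a_lb}\Big)_{l=1,2,3}.
\]
Then $(U_{12},U_{23},U_{31})$ reduces to $u(\Frob_\q)$. By \eqref{eq:Q} and Chebotarev, $Q\circ u$ vanishes on the nontrivial coset of $G_{K(i)}$. Taking second differences, the polar form of $Q$ vanishes on $u(G_{K(i)})$. This polar form is $\det((1,1,1),u,u')$. So $(1,1,1)$ and $u(G_{K(i)})$ span a proper subspace of $\overline\F_2^{\,3}$.

Let $c$ be complex conjugation. For $j\in(\Z/N)^\times$, choose $\gamma_j\in G_{\Q(i)}$ with $\gamma_j\zeta=\zeta^j$, and put $h_j=\gamma_j^{-1}c\gamma_jc$. This element fixes every abelian extension of $\Q$, so $\epsilon_0(h_j)=0$. For $b\ne0$, the number $1-\zeta^{2b}$ is a root of unity times $2\sin(2\pi b/N)$. Hence $\epsilon_{2b}(h_j)=1$ exactly when $\sin(2\pi b/N)$ and $\sin(2\pi jb/N)$ have opposite signs. Summing a geometric series gives
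\[
u(h_j)=\big(V(a_l)+V(a_l/j)\big)_{l},\qquad V(a)=\sum_{b=1}^{(N-1)/2}\zeta^{-2ab}=\frac1{1+\zeta^a}.
\]
Since $V(a)^2=V(2a)$, the span of $(1,1,1)$ and the $u(h_j)$ is stable under Frobenius. So it is killed by a nonzero linear form over $\F_2$, which must be the sum of two coordinates. Thus $V(a_l/j)+V(a_{l'}/j)$ is independent of $j$ for some $l\ne l'$. Comparing $j=1$ with $j=1/2$ shows that its value lies in $\F_2$. The value $0$ forces $a_l=a_{l'}$, and the value $1$ forces $a_l=-a_{l'}$. Both are impossible.
\end{proof}

\subsection{The Forms}

\begin{theorem}\label{thm:exists}
Let $n$ be as in the Main Theorem, and let $F'\supseteq F_n$ be a totally real field unramified at $3$. Then $\rho|_{G_{F'}}$ is the Galois representation of a non-CM newform over $F'$, of weight $2r_\tau+1$ at the places above $\tau$.
\end{theorem}

\begin{proof}
We check the hypotheses of Theorem~\ref{thm:lift}. Some $r_\tau$ is $0$ by assumption. Not all are, since the conjugates $2\cos(2\pi j/n)$ of a nonzero algebraic integer cannot all lie in $(0,1)$. So $r$ is non-constant. Hypothesis (2) follows from Lemma~\ref{lem:int}, as it is stable under finite extensions.

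By Lemmas~\ref{lem:int} and~\ref{lem:mod3}, $\rbar=\Ind\overline\xi$. Hence $\ad^0\rbar=\varepsilon\oplus\Ind\overline\varphi$, where $\varepsilon$ is the quadratic character of $F(i)/F$, and $\Ind\overline\varphi$ is irreducible. If $\rho$ were induced from a quadratic extension, the character of that extension would occur in $\ad^0\rbar$, and so would equal $\varepsilon$. Lemma~\ref{lem:mod8} excludes this. The representation $\rho$ is not scalar on any open subgroup, because some of its Hodge--Tate weights are distinct. By Clifford's theorem it is irreducible on every open subgroup. This proves (1).

On inertia at a place of $F'$ above $3$, the characters of $\ad^0\rbar$ are $1$ and $\overline\varphi^{\pm1}$, and the latter have order greater than two. The mod $3$ cyclotomic character has order exactly two there. So the local groups $H^0$ in (3) vanish. Moreover $i\notin F'(\zeta_3)$, and $\overline\varphi$ is nontrivial on $G_{F'(i,\zeta_3)}$. Thus $\rbar(G_{F'(\zeta_3)})$ is irreducible. Its order is prime to $3$, so it is adequate \cite[Appendix A]{BLGG}.

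Finally, let $\beta$ be the $3$-adic character of $G_{\Q(i)}$ attached to the curve $y^2=x^3-x$. For large and sufficiently divisible $N$, the representation $\Ind_{F'(i)}^{F'}(\xi\,(\beta/\beta^c)^N)$ lifts $\rbar$, comes from a regular newform, and is potentially diagonalizable. Its determinant has finite order, and becomes $\det\rho$ after a twist by a character of $3$-power order. Enlarging $S$ if necessary, we obtain (3).

Theorem~\ref{thm:lift} now gives the newform. It does not have CM, because its Galois representation is not induced.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take $F'=F_n$. The Ramanujan bound is part of Lemma~\ref{lem:int}. The formula for the eigenvalues holds because $\rho|_{G_K}=M(1)\otimes b$.

Let $m>1$ be prime to $6$. There is a power $j$ of $2$, possibly $1$, with $m/6<j<m/3$. If $j<m/4$, take $n=m$. Otherwise take $n=2m$; then $m-2j$ is prime to $n$ and lies in $(n/6,n/4)$. In both cases $F_n=\Q(\zeta_m)^+$. For $n=5$, the weight is $3$ at $\tau_2$ and $1$ at $\tau_1$.
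\end{proof}

\begin{remark}
For distinct primes $m\ge5$, the fields $\Q(\zeta_m)^+$ are linearly disjoint, and the weights of our forms are non-constant. So over any common totally real extension, the weights pulled back from two of them differ, even after Galois conjugation. These forms therefore lie in distinct classes under twisting, conjugation and base change.
\end{remark}

\begin{remark}
The construction of $\rho$ works with any coefficient prime $\ell$, and gives the compatible system of $\pi_n$. For almost all $\ell$ split in $F_n$, the $\ell$-adic representation is crystalline with Hodge--Tate weights $(0,0)$ at each place above $\ell$ of weight one, and hence is unramified there. Yet it comes from geometry, and the Zariski closure of its image contains $\SL_2$. This realizes unconditionally the behaviour that \cite{MS} deduced from local-global compatibility.
\end{remark}

\begin{thebibliography}{BLGG}
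\bibitem[A1]{A1} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[A2]{A2} P. Allen, \emph{On automorphic points in polarized deformation rings}, Amer. J. Math. 141 (2019).
\bibitem[AI]{AI} F. Andreatta and A. Iovita, \emph{Triple product $p$-adic $L$-functions associated to finite slope $p$-adic families of modular forms}, Duke Math. J. 170 (2021).
\bibitem[BLGG]{BLGG} T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{Serre weights for rank two unitary groups}, Math. Ann. 356 (2013).
\bibitem[B\"o]{Bo} G. B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001).
\bibitem[BC]{BC} J.-B. Bost and F. Charles, \emph{Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.
\bibitem[BT]{BT} K. Buzzard and R. Taylor, \emph{Companion forms and weight one forms}, Ann. of Math. 149 (1999).
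\bibitem[C]{C} F. Calegari, \emph{Irrationality of certain $p$-adic periods for small $p$}, Int. Math. Res. Not. (2005).
\bibitem[CDT]{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025).
\bibitem[Da]{Da} H. Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. 102 (2000).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem[DK]{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem[GPR]{GPR} F. Golfieri Madriaga, A. Pacetti and F. Rodriguez Villegas, \emph{On rank $2$ hypergeometric motives}, arXiv:2603.17978.
\bibitem[G]{G} J. Greene, \emph{Hypergeometric functions over finite fields}, Trans. Amer. Math. Soc. 301 (1987).
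\bibitem[H]{H} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in Arithmetic and Geometry II, Birkh\"auser, 1983.
\bibitem[HS]{HS} R. H\"ubl and I. Swanson, \emph{Discrete valuations centered on local domains}, J. Pure Appl. Algebra 161 (2001).
\bibitem[Ja]{Ja} F. Jarvis, \emph{On Galois representations associated to Hilbert modular forms}, J. Reine Angew. Math. 491 (1997).
\bibitem[Ji]{Ji} Y. Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426.
\bibitem[La]{La} R. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Studies 96, 1980.
\bibitem[MS]{MS} R. Moy and J. Specter, \emph{There exist non-CM Hilbert modular forms of partial weight one}, arXiv:1407.3872.
\bibitem[Mu]{Mu} A. Mudigonda, \emph{Computing Hilbert modular forms of nonparitious weight}, ANTS XVII (2026).
\bibitem[P1]{P1} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
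\bibitem[P2]{P2} L. Pan, \emph{A note on some $p$-adic analytic Hecke actions}, preprint (2020).
\bibitem[R]{R} D. Rees, \emph{Izumi's theorem}, in Commutative Algebra, MSRI Publ. 15, Springer, 1989.
\bibitem[Sen]{Sen} S. Sen, \emph{The analytic variation of $p$-adic Hodge structure}, Ann. of Math. 127 (1988).
\bibitem[Se1]{Se1} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).
\bibitem[Se2]{Se2} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, in Algebraic Number Fields, Academic Press, 1977.
\bibitem[Sh]{Sh} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).
\bibitem[Sk]{Sk} C. Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
\bibitem[Ta]{Ta} R. Taylor, \emph{On the meromorphic continuation of degree two $L$-functions}, Doc. Math., Extra Vol. (2006).
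\bibitem[Tr]{Tr} M. Tripathi, \emph{Hilbert modularity of finite-field hypergeometric functions with odd denominators}, arXiv:2612.23598.
\end{thebibliography}

\end{document}
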